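\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ul}{\underline}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Moving crack fronts for the elastic wave equation\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent According to Griffith's criterion, a crack in an elastic solid advances so that the energy release rate equals the toughness at every point of its front. We prove local existence and uniqueness for this free boundary problem in three-dimensional elastodynamics. The crack is plane and opens in mode I. Its front may have any smooth shape and any positive speed below the Rayleigh speed. The proof combines energy estimates along the front with the elliptic theory of the edge singularity across it. As an application, we justify first order perturbation theory for a straight front which runs into a region of variable toughness.
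\end{abstract}

\section{Introduction}

Near the edge of a crack, the displacement of an elastic body behaves like the square root of the distance to the edge. Griffith's criterion turns the coefficient of this singularity into a law of motion. In two dimensions the edge is a point, and the explicit solutions of Kostrov and Freund for a semi-infinite crack lead to an ordinary differential equation for its position \cite{freund, kostrov}. See \cite{hov} for a rigorous treatment of the antiplane formulas.

The mathematical theory of the wave equation outside a \emph{prescribed} growing crack is developed in \cite{caponi, clt, dmluc}. For the coupled problem, Dal Maso, Larsen and Toader \cite{dlt1, dlt2} construct evolutions in two dimensions. They impose a priori bounds on the smoothness of the motion and replace Griffith's criterion by a weak maximal dissipation condition. Cianci \cite{cianci} extends this approach to materials with memory. The related debonding problem has been solved in one dimension \cite{dln} and under radial symmetry \cite{lms}.

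In three dimensions the edge is a curve, whose points interact through the waves they emit. The available theory expands formally around a straight front in uniform motion. It was initiated for a scalar model by Rice, Ben-Zion and Kim \cite{rbk}, and for elasticity by Willis and Movchan \cite{wm}. It led to the discovery of waves which travel along the front \cite{mr, rf}; see also \cite{na}. To our knowledge, neither existence nor uniqueness has been proved for the nonlinear problem behind these expansions, even for short times and nearly straight fronts. This article proves both.

We consider an isotropic solid of density $1$ with stress $\sigma(u)=\lambda(\dv u)I+\mu(\nabla u+\nabla u^\top)$, where $\mu>0$ and $3\lambda+2\mu>0$. The coordinates are $(x,y,z)$, and the crack $\Gamma_t$ is an open subset of the plane $y=0$. In mode I the components $u_1,u_3$ are even in $y$ and $u_2$ is odd. The unknowns $u$ and $\Gamma$ then satisfy
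\begin{subequations}\label{P}
\begin{alignat}{2}
\partial_t^2u-\dv\sigma(u)&=0 &\quad&\text{for } y>0,\label{Pa}\\
\sigma_{12}=\sigma_{32}&=0 &&\text{for } y=0,\qquad \sigma_{22}=0\ \text{ on }\Gamma_t,\qquad u_2=0\ \text{ on }\{y=0\}\setminus\Gamma_t,\label{Pb}\\
G&=\kappa &&\text{on }\partial\Gamma_t .\label{Pc}
\end{alignat}
\end{subequations}
Here $\kappa(x,z)>0$ is the toughness, a given smooth function. If the front has outward normal speed $V$ and $u_2\sim k\sqrt{d}$ at distance $d$ behind it, the energy release rate is
\begin{equation}\label{G}
G=\frac\pi4\,\Lambda(V)\,k^2,\qquad \Lambda(V)=\mu\,\frac{4\alpha_p\alpha_s-(1+\alpha_s^2)^2}{\alpha_p(1-\alpha_s^2)},
\end{equation}
with $\alpha_p^2=1-V^2/(\lambda+2\mu)$ and $\alpha_s^2=1-V^2/\mu$. The Rayleigh speed $c_R$ is the zero of $\Lambda$ in $(0,\sqrt\mu)$.

We work with \emph{regular} solutions (Definition \ref{regdef}). They have locally finite energy and a smooth front with $0<V<c_R$, and near the front they are smooth up to a singularity of square root type. As is common for shock fronts \cite{metivier}, we prescribe the data in the form of a solution in the past, which encodes the compatibility conditions.\\

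\noindent\textbf{Theorem A.} \textit{Let $(u,\Gamma)$ be a regular solution of \eqref{P} for $-t_*<t\le0$, where $t_*>0$.}

\textit{a) It extends as a regular solution to a neighborhood of $\{t=0\}$. Any two extensions agree in a neighborhood of $\{t=0\}$.}

\textit{b) If the crack is bounded, the extension exists for $-t_*<t<T$ with some $T>0$. Two regular solutions with bounded cracks which agree for $t\le 0$ agree as long as both exist.}\\

No smallness is required of the curvature of the front, of its acceleration, or of the variation of $\kappa$. For small perturbations of a steady crack we reach any given time. Let $S(x-vt,y)$ be the steady solution with $k=1$ and $\Gamma_t=\{x<vt\}$, see \eqref{S}, and let $\kappa_0=\frac\pi4\Lambda(v)$.\\

\noindent\textbf{Theorem B.} \textit{Let $0<v<c_R$, $T>0$ and $\kappa=\kappa_0(1+\varepsilon g)$ with $g\in C_c^\infty(\{x>0\})$. For small $|\varepsilon|$ there is a unique regular solution of \eqref{P} for $t<T$ which equals the steady solution for $t\le0$ and outside a bounded set. Its crack is $\Gamma_t=\{x<\ell(t,z)\}$, and
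$$\sup|\ell-vt-\varepsilon\ell_1|\le C\varepsilon^2,$$
where $\ell_1$ is the front of the linearized problem.}\\

\noindent\textbf{Remark C.} \textit{These solutions satisfy Griffith's energy balance locally in space and time (Remark \ref{balance}). The theorems do not cover arrest of a part of the front, shear loading, or cracks which leave their plane. As usual in linear fracture mechanics, contact of the crack faces is not modeled.}\\

Our starting point is the description of waves outside a fixed screen which Gimperlein, Meyer, \"Ozdemir, Stark and Stephan \cite{gmoss} use to design graded meshes, and which builds on work of Plamenevskii \cite{plam}. At each time the solution has the edge singularity of the elliptic problem, while it is smooth in time and along the edge. We use this splitting to close nonlinear estimates. Energy estimates control the derivatives in $(t,z)$. The elliptic crack problem in $(x,y)$ then converts them into the pointwise bound $|\nabla u|\lesssim r^{-1/2}$ at distance $r$ from the front.

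The obstacle is that a displacement of the front changes $u$ by a multiple of $\partial_xu$, which has infinite energy. We therefore shift each circle of radius $r$ around the front by its own amount $\psi(t,r,z)$, and fix $\psi$ by an orthogonality condition on that circle. Problem \eqref{P} becomes a quasilinear wave system in a fixed domain, with Griffith's criterion as the natural boundary condition for $\psi$ at $r=0$. Its energy is coercive for all $v<c_R$ (Theorem \ref{coercive}), and it can be solved without loss of derivatives.

This construction is related to the domain variations used for the elliptic thin one-phase problem \cite{dsr}, to Alinhac's good unknown \cite{alinhac}, and to the orthogonality conditions of modulation theory \cite{weinstein}. The static counterpart of the coercivity is Rice's stability of a straight front \cite{rice}. Differentiation in time before iterating is a standard device for quasilinear problems, see \cite{dh}.\\

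\noindent\emph{Plan of the article:} Section \ref{asy} describes the singularity at a moving front. Section \ref{var} transforms \eqref{P} to a fixed domain, and Section \ref{lin} estimates the linearized problem. Theorem A is proved in Section \ref{nonlin} and Theorem B in Section \ref{appl}.

\section{Asymptotic expansions at the crack front}\label{asy}

\subsection{Singularities for steady cracks}

Fix $0<v<c_R$ and write $\Lambda=\Lambda(v)$. Let $(r,\theta)$ be polar coordinates in $H=\{(x,y):y>0\}$. We call a vector field \emph{admissible} if its second component vanishes for $y=0$, $x>0$. Fields of the form $u(x-vt,y,z)$ are governed by
$$a(u,\varphi)=\int_{y>0}\sigma(u):\nabla\varphi-v^2\,\partial_xu\cdot\partial_x\varphi .$$
We use two classical inequalities in the half-space. The integral $\int\sigma(u):\nabla u$ dominates $c\|\nabla u\|_{L^2}^2$, by Korn's inequality. It also dominates $c_R^2\|\nabla_{x,z}u\|^2_{L^2}$, because Rayleigh waves form the bottom of the spectrum at each tangential wave vector. Hence
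\begin{equation}\label{korn}
a(u,u)\gtrsim\|\nabla u\|_{L^2}^2 .
\end{equation}
The same holds for the Hermitian form $a_\eta$ on $H$ obtained by replacing $\partial_z$ with $i\eta$, $\eta\in\R$.

For $\eta=0$, the component $u_3$ of a solution is harmonic in $(x,\alpha_sy)$ and has a Neumann condition on $y=0$. The other components are given by holomorphic potentials \cite[Section 4.3]{freund}:
$$u_1=\re\big(f_p(x+i\alpha_py)+\alpha_sf_s(x+i\alpha_sy)\big),\qquad u_2=-\im\big(\alpha_pf_p(x+i\alpha_py)+f_s(x+i\alpha_sy)\big).$$
Set $g_1=2\alpha_pf_p+(1+\alpha_s^2)f_s$ and $g_2=(1+\alpha_s^2)f_p+2\alpha_sf_s$, as functions of one variable $\zeta$. This substitution is invertible since $\Lambda\neq0$. On $y=0$ we have, with a real constant $c$,
\begin{equation}\label{pot}
\sigma_{12}=-\mu\im g_1',\qquad\sigma_{22}=-\mu\re g_2',\qquad u_2=-\im(cg_1+\mu\Lambda^{-1}g_2).
\end{equation}
The choice $g_1=0$, $g_2=-\mu^{-1}\Lambda\zeta^{1/2}$, $u_3=0$ defines the field $S$. It is homogeneous of degree $\frac12$, and
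\begin{equation}\label{S}
S_2=(-x)_+^{1/2},\qquad \sigma_{22}(S)=\tfrac12\Lambda\,x_+^{-1/2},\qquad\sigma_{12}(S)=\sigma_{32}(S)=0\qquad\text{on } y=0 .
\end{equation}

For $g_1=0$ and $g_2=Ce^{i\zeta}$, \eqref{pot} gives $\sigma_{22}=-\Lambda u_2$. Thus $\Lambda(v)$ is the minimum of $\int_0^\infty(\sigma(u):\overline{\nabla u}-v^2|u|^2)\,dy$ over fields $u(y)e^{ix}$ with $u_2(0)=1$. In particular $\Lambda$ is nonincreasing in $v$. By rotation and scaling, the corresponding minimum for $a$ at a wave vector $(\xi,\eta)$ of length $\rho$ is $\rho\Lambda(v|\xi|/\rho)\ge\rho\Lambda(v)$. With the unitary Fourier transform of $\phi=u_2|_{y=0}$ we obtain
\begin{equation}\label{dtn}
a(u,u)\ge\Lambda\int(\xi^2+\eta^2)^{1/2}\,|\hat\phi(\xi,\eta)|^2 .
\end{equation}
For fields which are periodic in $z$, the integral in $\eta$ is a sum.

Let $\dot H$ be the completion of the admissible fields in $C_c^\infty(\overline H)$ in the norm $\|\nabla u\|_{L^2}$. The constants in the next lemma are locally uniform in $v$.

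\begin{lemma}\label{unit}
Let $X=L^4$ or $X=C^{1/5}$. Let $F$ be supported in $\frac12\le r\le2$, with $\|F\|_X\le1$. Let $u\in\dot H$ solve $a_0(u,\varphi)=\int F:\nabla\varphi$ for all $\varphi\in\dot H$. Then $\|\nabla u\|_{X(\{1/8<r<8\})}\lesssim1$, and for some number $k$ with $|k|\lesssim 1$
$$|\nabla u|+r|\nabla^2u|\lesssim r^{-1}\quad(r\ge4),\qquad|\nabla(u-kS)|+r|\nabla^2(u-kS)|\lesssim1\quad(r\le\tfrac14).$$
\end{lemma}
\begin{proof}
By \eqref{korn} we have $\|\nabla u\|_{L^2}\lesssim1$, and the boundary conditions on both half-axes are elliptic. The local $L^p$ and Schauder estimates for systems in divergence form give all assertions outside a small half-disc around $0$.

In this half-disc $u_3$ is smooth. The derivatives of the potentials lie in $L^2$, since their real and imaginary parts are linear combinations of the entries of $\nabla u$. By \eqref{pot}, $g_1'$ and $\zeta^{1/2}g_2'$ are real on the punctured real axis. They extend by reflection to a punctured disc, and the $L^2$ bound removes the singularity at $0$. So $g_1'=O(1)$ and $g_2'=C\zeta^{-1/2}+O(|\zeta|^{1/2})$ with $C$ real. Cauchy's estimates give the stated bounds.
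\end{proof}

Put $s=\log r$. We use the spaces
$$X_0=L^2(dr\,d\theta),\qquad X_1=L^4(dr\,d\theta),\qquad X_2=C^{1/5}(\R_s\times[0,\pi]_\theta).$$
The last one consists of bounded, uniformly H\"older continuous functions and is an algebra. Let $q_1=2$ and $q_2=\frac52$. On $\{r\le R\}$, the inequalities of H\"older and Sobolev give for $j=1,2$
\begin{equation}\label{emb}
\|g\|_{L^{q_j}(dx\,dy)}\lesssim_R\|r^{1/2}g\|_{X_{j-1}},\qquad\|r^{1/2}g\|_{X_j}\lesssim_R\|g\|_{W^{1,q_j}(dx\,dy)} .
\end{equation}

\begin{lemma}\label{divform}
Let $f\in L^{q_j}(H)$ be supported in $r\le R$, with norm at most $1$ and $\int f_1=\int f_3=0$. Then there is $F$ with $\int f\cdot\varphi=\int F:\nabla\varphi$ for all admissible $\varphi\in H^1(H)$. It satisfies $\|F\|_{W^{1,q_j}(\{r<3R\})}\lesssim_R1$, and $|F|+r|\nabla F|\lesssim_Rr^{-2}$ for $r\ge2R$.
\end{lemma}
\begin{proof}
Fix a smooth vector field supported in $r\le R$ whose normal component on $y=0$ is supported in $x>0$ and has nonzero integral. After subtracting a multiple of its divergence from $f_2$, we may assume $\int f_2=0$. Now take for $F$ the gradient of the Newton potential of the even extension of $f$.
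\end{proof}

\subsection{Singularities for curved fronts}

We write $\tau=(t,z)$. A function is \emph{conormal} if it is bounded together with all its derivatives in $(\tau,s,\theta)$.

\begin{definition}\label{regdef}
A solution $(u,\Gamma)$ of \eqref{Pa}, \eqref{Pb} is regular if the following conditions hold.

(i) The front $\Sigma=\bigcup_t\{t\}\times\partial\Gamma_t$ is smooth, with $0<V<c_R$. Near each of its points, after a rigid motion of the $(x,z)$-plane, $\Gamma_t=\{x<\ell(t,z)\}$.

(ii) Near such a point, $\bar u(t,x,y,z)=u(t,x+\ell(t,z),y,z)$ satisfies $|\partial_\tau^\gamma\partial_{x,y}^\beta\bar u|\le C_{\beta\gamma}(1+r^{1/2-|\beta|})$ for all $\beta,\gamma$.

(iii) Away from $\Sigma$, $u$ is a weak solution, locally of class $C_t(H^1)\cap C^1_t(L^2)$.
\end{definition}

Condition (ii) does not depend on the coordinates. It says that $u$ and $r^{1/2}\nabla u$ stay bounded under repeated differentiation along vector fields tangent to $\Sigma$. For solutions defined for $t\le0$, the conditions are required up to $t=0$.

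At a point of the front, $V=\ell_t/N$ with $N=(1+\ell_z^2)^{1/2}$. Let $S_\tau(x,y)$ be the steady field of speed $V$, evaluated at $(x/N,y)$, with its components rotated into the frame of the front.

\begin{theorem}\label{expansion}
For a regular solution there is a smooth function $k(\tau)$ such that $r^{1/2}\nabla_{x,y}(\bar u-kS_\tau)$ and all its derivatives in $(\tau,s,\theta)$ are $O(r^{1/4})$, locally uniformly in $\tau$.
\end{theorem}
\begin{proof}
Since $\nabla u=O(r^{-1/2})$, the weak form of the equations holds across the front. For $\bar u$, the derivatives $\partial_\tau$ are replaced by $\partial_\tau-\ell_\tau\partial_x$. Fix $\tau$ and cut off $\bar u$ in $r$. After the linear change of variables just described, the terms which contain only derivatives in $(x,y)$ give the form $a_0$ with speed $V$. The remaining terms give a right hand side $\int F:\nabla\varphi+f\cdot\varphi$ with compact support, where $F\in X_2$ and $f=O(r^{-1/2})$. Testing with constants shows that $\int f_1=\int f_3=0$. By Lemma \ref{divform} with $j=2$ we may absorb $f$ into $F$.

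Split $F$ into pieces supported in $r\sim2^j$. After rescaling, they have H\"older norms $\lesssim n_j=\min\{1,4^{-j}\}$. By Lemma \ref{unit}, the gradient of the $j$-th solution is $O(2^jn_j/r)$ for $r\gtrsim2^j$. For $r\lesssim2^j$ it equals $k_j\nabla S_\tau+O(n_j)$, with $|k_j|\lesssim2^{j/2}n_j$. Summation gives $\nabla\bar u=k\nabla S_\tau+O(|\log r|)$ with $k=\sum k_j$.

The function $r^{1/2}\nabla_{x,y}\bar u$ is conormal. Hence its limit as $s\to-\infty$ is smooth, and so is $k$. The bounds for the derivatives follow by interpolation on unit intervals in $s$.
\end{proof}

This $k$ is the coefficient in \eqref{G}, so that \eqref{Pc} is meaningful for regular solutions.

\section{Variational formulation and Sobolev spaces}\label{var}

A \emph{pair} $Y=(w,\psi)$ consists of an admissible field $w(t,x,y,z)$ and a scalar function $\psi(t,r,z)$. We write $Y^0=\psi|_{r=0}$. If $|\partial_r\psi|\le\frac12$, the pair defines a displacement $u$ and a front $\ell$ by
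\begin{equation}\label{ansatz}
\Psi(t,x,y,z)=(t,x+vt+\psi,y,z),\qquad u\circ\Psi=S+w,\qquad\ell=vt+Y^0 .
\end{equation}
Set $dm=dr\,d\theta\,dz$ and
$$\ul Y=(r^{1/2}w,\psi),\qquad D_\perp Y=(r^{1/2}\nabla_{x,y}w,\partial_r\psi),\qquad DY=(\partial_t\ul Y,\partial_z\ul Y,D_\perp Y).$$
Superscripts $t$, $\tau$, $\perp$ denote the corresponding blocks of vectors and matrices. A pair is called conormal if $\ul Y$ and $DY$ are.

Let $\mathcal L(u)=\frac12\sigma(u):\nabla u-\frac12|\partial_tu|^2$ and $J=1+\cos\theta\,\partial_r\psi$. By the chain rule, $(\partial_xu)\circ\Psi=J^{-1}\partial_x(S+w)$, and
$$(\partial_ju)\circ\Psi=\partial_j(S+w)-\partial_j(vt+\psi)\,(\partial_xu)\circ\Psi,\qquad j=t,y,z.$$
As $r^{1/2}\nabla S$ depends only on $\theta$, there is a smooth function $L$ with
$$rJ\,\mathcal L(u)\circ\Psi=L(\theta,DY).$$
So the action is $\int L(\theta,DY)\,dm\,dt$, and its integrand has no singular coefficients. Let $\partial L$ be the gradient in the second argument, and set
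$$A(\theta,P)=\partial L(\theta,P)-\partial L(\theta,0),\qquad M_0(\theta)=\partial^2L(\theta,0).$$

Many pairs describe the same $(u,\ell)$. To select one, choose $\Theta\in C_c^\infty((0,\pi);\R^3)$ with $\int\Theta\,d\theta=0$ such that
$$\Pi w=r^{1/2}\int_0^\pi w\cdot\Theta\,d\theta\qquad\text{satisfies}\qquad\Pi(\partial_xS)=1 .$$
This is possible because $r^{1/2}\partial_xS$ is not constant, by \eqref{S}. A pair is \emph{normalized} if $\Pi w=0$ for all $t,r,z$.

Let $\mathcal V$ be the space of time independent normalized pairs with $w\in H^1(H\times\R)$ and $\psi\in H^1(\R_+\times\R)$. Let $\mathcal V_\perp$ be its analogue without the variable $z$. Both are invariant under multiplication by bounded Lipschitz functions of $(r,z)$, respectively of $r$. They are also invariant under the dilations
\begin{equation}\label{dil}
Y_\delta=\big(\delta^{-1/2}w(\delta\,\cdot),\ \delta^{-1}\psi(\delta\,\cdot)\big),\qquad DY_\delta=(DY)(\delta\,\cdot).
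\end{equation}
A \emph{test pair} $\tY=(\tilde w,\tilde\psi)$ takes values in $\mathcal V$, has compact support in time, and satisfies $\ul\tY,D\tY\in L^2(dm\,dt)$. Given a function $h(t,z,p)$, we define
$$\mathcal N(Y;\tY)=\int A(\theta,DY)\cdot D\tY\,dm\,dt+\int h(t,z,Y^0)\,\tY^0\,dz\,dt .$$

\begin{theorem}\label{equiv}
Let $h=\frac12(\kappa(vt+p,z)-\kappa_0)$. Let $Y$ be a normalized conormal pair on a cylinder $\mathcal C=\{t\in I,\ |(r,z)|<\rho\}$, with $\sup|DY|$ small. Then \eqref{ansatz} is a regular solution of \eqref{P} in $\Psi(\mathcal C)$ if and only if $\mathcal N(Y;\tY)=0$ for all test pairs supported in $\mathcal C$.
\end{theorem}

The proof uses the following minimality property of the steady crack. It will also yield the coercivity.

\begin{lemma}\label{minimal}
Let $w$ and $\psi$ be smooth, independent of $t$, $2\pi$-periodic in $z$ and zero for large $r$. The pair $Y$ need not be normalized. Let $\dot\phi=(w_2-\psi\,\partial_xS_2)|_{y=0}$. Then, with integrals over one period,
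\begin{align}
\int\partial L(\theta,0)\cdot DY\,dm&=-\frac{\kappa_0}2\int Y^0\,dz,\label{first}\\
\int M_0DY\cdot DY\,dm&\ge\Lambda\int\big((\xi^2+\eta^2)^{1/2}-|\xi|\big)\,|\hat{\dot\phi}|^2 .\label{second}
\end{align}
If $\psi$ vanishes near $r=0$, the left hand side of \eqref{second} equals $a(\dot u,\dot u)$, where $\dot u=w-\psi\,\partial_xS$.
\end{lemma}
\begin{proof}
We begin with an inequality in one variable. Let $\phi\in H^{1/2}(\R)$ have compact support, and suppose that $(-x)_+^{1/2}+\phi$ vanishes for $x>b$. We claim that
\begin{equation}\label{oned}
j(\phi):=\big\||\partial_x|^{1/2}\phi\big\|_{L^2}^2-\int x_+^{-1/2}\phi\,dx\ \ge\ -\frac{\pi b}4 .
\end{equation}
Let $\phi_b=(b-x)_+^{1/2}-(-x)_+^{1/2}$. Its harmonic extension is $\im((\zeta-b)^{1/2}-\zeta^{1/2})$, so that $2|\partial_x|\phi_b=x_+^{-1/2}-(x-b)_+^{-1/2}$. Since $\phi-\phi_b$ vanishes for $x>b$, we find $j(\phi)=j(\phi_b)+\||\partial_x|^{1/2}(\phi-\phi_b)\|_{L^2}^2$. For either sign of $b$,
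$$j(\phi_b)=-\frac12\int\big(x_+^{-1/2}+(x-b)_+^{-1/2}\big)\phi_b\,dx=-\frac{\pi b}4 .$$
This proves \eqref{oned}.

Now let $S+d_\varepsilon$ be the displacement defined by $\varepsilon Y$ at $t=0$. Let $\phi_\varepsilon$ be the trace of the second component of $d_\varepsilon$. Then $d_\varepsilon\in H^1$ has compact support, and by a change of variables
$$\mathcal P(\varepsilon):=\int\big(L(\theta,\varepsilon DY)-L(\theta,0)\big)\,dm=a(S,d_\varepsilon)+\tfrac12a(d_\varepsilon,d_\varepsilon).$$
By \eqref{S}, $a(S,d_\varepsilon)=-\frac\Lambda2\int x_+^{-1/2}\phi_\varepsilon$. We use \eqref{dtn}, and then \eqref{oned} for each $z$ with $b=\varepsilon Y^0(z)$:
$$\mathcal P(\varepsilon)+\frac{\varepsilon\kappa_0}2\int Y^0\,dz\ \ge\ \frac\Lambda2\int\big((\xi^2+\eta^2)^{1/2}-|\xi|\big)|\hat\phi_\varepsilon|^2\ \ge\ 0 .$$
The function $\mathcal P$ is smooth, and $\varepsilon$ may have either sign. This gives \eqref{first}. Further, $\phi_\varepsilon/\varepsilon\to\dot\phi$ in $L^1$, so that \eqref{second} follows from Fatou's lemma.

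If $\psi$ vanishes near $r=0$, then $a(S,d_\varepsilon)=0$ and $d_\varepsilon/\varepsilon\to\dot u$ in $H^1$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
Write $\psi=Y^0+rq$. Then $q$ is conormal, and $q$, $\partial_sq$ are small. The map $(x,y)\mapsto(x+rq,y)$ and its inverse therefore preserve conormal functions. As $\bar u(t,x+rq,y,z)=S+w$, conditions (i) and (ii) of Definition \ref{regdef} hold.

For any pair $\tY$ put $\varphi=\tilde w\circ\Psi^{-1}$ and $\chi=\tilde\psi\circ\Psi^{-1}$. Differentiation of the action gives
\begin{equation}\label{variation}
\int\partial L(\theta,DY)\cdot D\tY\,dm\,dt=E(\varphi)+I(\chi),
\end{equation}
where
$$E(\varphi)=\int\sigma(u):\nabla\varphi-\partial_tu\cdot\partial_t\varphi,\qquad I(\chi)=\int\mathcal L(u)\,\partial_x\chi-\partial_xu\cdot\big(\sigma(u)\nabla\chi-\partial_tu\,\partial_t\chi\big).$$
If $\chi$ is Lipschitz and vanishes on the front, an integration by parts in $x$ shows that $I(\chi)=-E(\chi\,\partial_xu)$.

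Suppose that $u$ satisfies \eqref{Pa} and \eqref{Pb}. Then $E(\varphi)=0$, and $I(\chi)$ depends only on the values $\tY^0$ of $\chi$ on the front. For smooth $\tY^0$ we may thus take $\chi=\tY^0\chi_0((x-\ell)/\delta,y/\delta)$, where $\chi_0\in C_c^\infty$ equals $1$ near $0$. Let $\delta\to0$. The terms with a derivative on $\tY^0$ are $O(\delta)$. By Theorem \ref{expansion}, the others converge to $\int\tY^0I_\tau\,d\tau$. Here $I_\tau$ is the integral in $(x,y)$ of the integrand of $I(\chi_0)$, formed for the steady field $kS_\tau$ and the tangent front. The factor $N$ cancels between $\partial_x$ and $dx$. So \eqref{first}, for the speed $V$, gives $I_\tau=-G/2$.

By density, \eqref{variation} equals $-\frac12\int G\,\tY^0$ for all test pairs. This applies in particular to $Y=0$, where $G=\kappa_0$. Subtracting, we obtain
\begin{equation}\label{NG}
\mathcal N(Y;\tY)=\frac12\int(\kappa-G)\,\tY^0\,dz\,dt .
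\end{equation}
Hence $\mathcal N(Y;\cdot)=0$ for a solution of \eqref{P}.

Conversely, assume $\mathcal N(Y;\cdot)=0$. Let $\varphi$ be smooth and compactly supported in $\Psi(\mathcal C)\setminus\Sigma$, with $\varphi_2=0$ on the unbroken part of the plane. Since $\Pi((\partial_xu)\circ\Psi)$ is close to $1$, we can define a normalized pair by
$$\tilde\psi=-\frac{\Pi(\varphi\circ\Psi)}{\Pi((\partial_xu)\circ\Psi)},\qquad\tilde w=\varphi\circ\Psi+\tilde\psi\,(\partial_xu)\circ\Psi .$$
It has $\tY^0=0$, and \eqref{variation} gives $0=\mathcal N(Y;\tY)=E(\varphi)$. So \eqref{Pa} and \eqref{Pb} hold. Now \eqref{NG} with $\tilde w=0$ gives \eqref{Pc}.
\end{proof}

\begin{remark}\label{balance}
The computation of $I(\chi)$ also applies with $\partial_t$ in place of $\partial_x$, and $\partial_t=-\ell_t\partial_x$ on the leading term. For the energy density $e=\frac12\sigma(u):\nabla u+\frac12|\partial_tu|^2$ of a regular solution of \eqref{P} it gives
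$$\int_{y>0} e\,\partial_t\chi-\partial_tu\cdot\sigma(u)\nabla\chi=\frac12\int\kappa\,\ell_t\,\chi|_\Sigma\,dz\,dt .$$
Thus each half-space supplies the energy $\kappa/2$ per unit of new crack area.
\end{remark}

\section{Estimates for the linearized problem}\label{lin}

\subsection{Coercivity below the Rayleigh speed}

Let $D'Y=(\partial_z\ul Y,D_\perp Y)$ be the spatial part of $DY$, and $M'$ the corresponding block of a matrix $M$. The norm of $L^2(dm)$ is denoted by $\|\cdot\|$.

\begin{theorem}\label{coercive}
For all $Y\in\mathcal V$,
$$\int M_0'D'Y\cdot D'Y\,dm\gtrsim\|D'Y\|^2,\qquad-\int M_0^{tt}\,\ul Y\cdot\ul Y\,dm\gtrsim\|\ul Y\|^2 .$$
\end{theorem}
\begin{proof}
Let $\dot u=w-\psi\,\partial_xS$. For a normalized pair,
\begin{equation}\label{inverse}
\psi=-\Pi\dot u,\qquad w=\dot u-(\Pi\dot u)\,\partial_xS .
\end{equation}
The second integral in the theorem equals $\int|\dot u|^2\,dx\,dy\,dz$, so that \eqref{inverse} gives the second inequality.

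As $\int\Theta=0$, an integration by parts expresses $\Pi\dot u$ through $\partial_\theta\dot u$. Hence $\psi/r$ and $\partial_r\psi$ are integrals of $r^{1/2}\nabla_{x,y}\dot u$ against smooth functions of $\theta$. It follows that
\begin{equation}\label{K}
D_\perp Y=K(r^{1/2}\nabla_{x,y}\dot u),
\end{equation}
where $K$ acts only in $\theta$. It is the sum of the inclusion $g\mapsto(g,0)$ and an integral operator with smooth kernel.

A Fourier transform in $z$ decomposes the first integral into Hermitian forms $B_\eta$ on $\mathcal V_\perp$. We have to show
\begin{equation}\label{Beta}
B_\eta(Y,Y)\gtrsim\|D_\perp Y\|_{X_0}^2+\eta^2\|\ul Y\|_{X_0}^2 .
\end{equation}
By \eqref{dil}, complex conjugation and continuity in $\eta$, it suffices to consider $\eta=1$.

If $Y^0=0$, the last assertion of Lemma \ref{minimal} extends by density and Hardy's inequality:
\begin{equation}\label{Ba}
B_\eta(Y,Y)=a_\eta(\dot u,\dot u).
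\end{equation}
This identity does not require $Y$ to be normalized. By \eqref{korn}, \eqref{inverse} and \eqref{K}, $B_1$ is coercive on the hyperplane $\{Y^0=0\}$ of $\mathcal V_\perp$. So there is $Y_*\in\mathcal V_\perp$ with $Y_*^0=1$ which is $B_1$-orthogonal to this hyperplane. It remains to show that $B_1(Y_*,Y_*)>0$.

Apply \eqref{second} to $\re(Y(x,y)e^{iz})$. We obtain
$$B_1(Y,Y)\gtrsim\int\big((\xi^2+1)^{1/2}-|\xi|\big)|\hat{\dot\phi}(\xi)|^2\,d\xi,\qquad\dot\phi=w_2(x,0)+\tfrac12\psi(|x|)(-x)_+^{-1/2}.$$
The map $Y\mapsto\dot\phi$ is continuous from $H^1\times H^1$ to $L^1+L^2$. By density and Fatou's lemma the inequality therefore holds for $Y_*$. Since $Y_*^0=1$, the corresponding $\dot\phi$ is not square integrable near $0$. In particular it is not zero.
\end{proof}

\subsection{Pointwise estimates across the front}

In the usual crack problem, a source $\dv F$ with $F\sim r^{-1/2}$ produces a term $r^{1/2}\log r$. The next theorem shows that no logarithm arises when the front is free to move.

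\begin{theorem}\label{elliptic}
There is $\varepsilon_0>0$ with the following property. Let $\|M^{\perp\perp}-M_0^{\perp\perp}\|_{X_2}\le\varepsilon_0$. Suppose that $Y\in\mathcal V_\perp$, $F$ and $F_0$ are supported in $r\le R$, and
\begin{equation}\label{ell}
\int M^{\perp\perp}D_\perp Y\cdot D_\perp\tY\,dr\,d\theta=\int F\cdot D_\perp\tY+F_0\cdot\ul\tY\,dr\,d\theta\qquad\text{for all }\tY\in\mathcal V_\perp .
\end{equation}
Then for $j=1,2$
$$\|D_\perp Y\|_{X_j}\lesssim_R\|F\|_{X_j}+\|F_0\|_{X_{j-1}} .$$
\end{theorem}
\begin{proof}
Let $\mathcal G$ be the closure of $D_\perp\mathcal V_\perp$ in $X_0$. By \eqref{Beta}, $B_0$ is coercive on $\mathcal G$. So the problem $B_0(Y,\tY)=\int F\cdot D_\perp\tY$ defines a bounded operator $\mathcal T:X_0\to\mathcal G$, $F\mapsto D_\perp Y$. It commutes with dilations. We claim that $\mathcal T$ is also bounded in the norms of $X_1$ and $X_2$.

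Let $\chi(r)$ be a cut-off function equal to $1$ near $0$. Apply \eqref{Ba} to $Y-(0,Y^0\chi(r/\delta))$ and let $\delta\to\infty$. This shows that $B_0(Y,Y)=a_0(\dot u,\dot u)$ for every $Y$, where now
$$\dot u=w-(\psi-Y^0)\,\partial_xS\in\dot H .$$
With this definition, \eqref{K} holds on $\mathcal G$. By \eqref{inverse}, every element of $\dot H$ occurs. Hence the field $\dot u$ which belongs to $\mathcal TF$ solves $a_0(\dot u,\varphi)=\int r^{-1/2}K^*F:\nabla\varphi\,dx\,dy$ for all $\varphi\in\dot H$.

Suppose that $F$ is supported in $\frac12\le r\le2$. Then Lemma \ref{unit} applies to $\dot u$. Let $k$ be the resulting coefficient, and test with $\tY=(0,\chi(r/\delta))$. For small $\delta$,
$$0=B_0(Y,\tY)=B_0((\dot u,0),\tY)=k\,B_0((S,0),(0,\chi))+O(\delta^{1/2}).$$
The integral $I(\chi)$ is quadratic in $u$, and it equals $-\kappa_0/2$ for $u=S$ by \eqref{first}. Thus $B_0((S,0),(0,\chi))=-\kappa_0$, and $k=0$.

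By Lemma \ref{unit} and \eqref{K}, the local $L^4$ or H\"older norm of $\mathcal TF$ in the variables $(s,\theta)$ is therefore $\lesssim e^{-|s|/2}\|F\|_{X_j}$. For general $F$ we use a dyadic partition of unity and sum. This proves the claim for $X_2$. It also proves it for $X_1=L^4(e^sds\,d\theta)$, because $e^{-|s|/2+s/4}$ is integrable.

Next we remove $F_0=(F_0^w,F_0^\psi)$. Test \eqref{ell} with pairs which equal $(e_1,0)$, $(e_3,0)$ or $(0,1)$ for $r\le R$. This shows that $f=r^{-1/2}F_0^w$ has $\int f_1=\int f_3=0$, and that $\int F_0^\psi\,dr\,d\theta=0$. We apply Lemma \ref{divform} to $f$ and integrate the term with $F_0^\psi$ by parts in $r$. By \eqref{emb}, the right hand side of \eqref{ell} becomes $\int F_1\cdot D_\perp\tY$ with
$$\|F_1\|_{X_0\cap X_j}\lesssim_R\|F\|_{X_j}+\|F_0\|_{X_{j-1}}.$$
Now $(1+\mathcal T(M^{\perp\perp}-M_0^{\perp\perp}))D_\perp Y=\mathcal TF_1$. For small $\varepsilon_0$ the Neumann series converges both in $X_0$ and in $X_0\cap X_j$.
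\end{proof}

From \eqref{emb} we also note that, for pairs supported in $r\le R$,
\begin{equation}\label{low}
\|\ul Y\|_{X_j}\lesssim_R\|D_\perp Y\|_{X_{j-1}},\qquad|Y^0|\lesssim_R\|D_\perp Y\|_{X_0}.
\end{equation}

\subsection{The time dependent problem}

Let $M$ be a symmetric matrix function with $|M-M_0|\le\varepsilon_0$. We decrease $\varepsilon_0$ so that Theorem \ref{coercive} holds for $M$. With a function $b(\tau)$, we consider the equation
\begin{equation}\label{L}
\int M\,DZ\cdot D\tY\,dm\,dt+\int b\,Z^0\tY^0\,dz\,dt=\int F\cdot D\tY+F_0\cdot\ul\tY\,dm\,dt
\end{equation}
for a normalized pair $Z$ and all test pairs supported in $t<T$. Sources $\int g\,\tY^0dz\,dt$ on the front are included. Indeed, $g\tY^0=-\int g\,\partial_r(\chi\tilde\psi)\,dr$ for a cut-off function $\chi(r)$.

\begin{lemma}\label{energy}
Let $b$, $\partial_tb$ and $\partial_tM$ be bounded. Let $Z$ be smooth in $t$ with values in $\mathcal V$.

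a) If $Z$ solves \eqref{L}, and $Z$ and $F$ vanish for $t\le t_0$, then for $t_0\le t<T$
$$\|DZ(t)\|^2+\|\ul Z(t)\|^2\lesssim\int_{t_0}^t\|\partial_tF\|^2+\|F_0\|^2 .$$

b) There is a constant $c_1$, independent of $M$ and $b$, with the following property. Suppose that over a ball of radius $\rho$ in the $(r,z)$-half-plane $Z$ solves \eqref{L} without sources and vanishes for $t\le t_0$. Then $Z(t)=0$ over the concentric ball of radius $\rho-c_1(t-t_0)$. Here $Z$ need only be defined over the ball.
\end{lemma}
\begin{proof}
For a bounded Lipschitz weight $\omega(r,z)\ge0$ set
$$E_\omega=\frac12\int\omega^2\big(M'D'Z\cdot D'Z-M^{tt}\partial_t\ul Z\cdot\partial_t\ul Z\big)\,dm+\frac12\int b\,|(\omega Z)^0|^2\,dz .$$
We apply Theorem \ref{coercive} to $\omega Z$ and $\omega\partial_tZ$, and use the trace inequality $|\psi(0)|^2\le2\|\psi\|_{L^2}\|\partial_r\psi\|_{L^2}$. This gives
$$\|\omega DZ\|^2\le C\big(E_\omega+C\||\nabla\omega|\ul Z\|^2\big)+C'\|\omega\ul Z\|^2 .$$
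Here and below $C$ depends only on $M_0$, while $C'$ may depend on the bounds for $b$, $\partial_tb$, $\partial_tM$.

Now test \eqref{L} at each time with $\omega^2\partial_tZ$. By symmetry of $M$, the mixed terms which contain $D'\partial_tZ$ and $\partial_t\ul Z$ cancel. In the absence of sources we obtain
$$\frac{d}{dt}E_\omega\le C\int\omega|\nabla\omega||DZ|^2dm+C'\big(\|\omega DZ\|^2+\|(\omega+|\nabla\omega|)\ul Z\|^2\big).$$

For a), take $\omega=1$. The sources contribute $\int(F_0-\partial_tF^t)\cdot\partial_t\ul Z+F'\cdot D'\partial_tZ$, where $F'$ is the spatial part of $F$. Integrate the last term by parts in time and apply Gronwall's lemma.

For b), let $d$ be the distance to the center and $\omega=(e^{-nd}-e^{-n\rho})_+$. Then $|\nabla\omega|\le n\omega+ne^{-n\rho}$. Let
$$\mathcal E=E_\omega+C_1n^2\|\omega\ul Z\|^2+C_Zn^2e^{-2n\rho},$$
where $C_1$ is large depending on $M_0$, and $C_Z$ is large depending on $Z$. For large $n$ the two inequalities give $\|\omega DZ\|^2+n^2\|\omega\ul Z\|^2\le C\mathcal E$ and $\frac d{dt}\mathcal E\le2c_1n\,\mathcal E$. Hence $\|\omega\ul Z(t)\|\lesssim e^{-n(\rho-c_1(t-t_0))}$. Let $n\to\infty$.
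\end{proof}

Fix $t_0<T$ and $R_0$, and put $R=R_0+c_1(T-t_0)$. We consider functions for $t<T$ which vanish for $t\le t_0$ and for $|(r,z)|> R$. Such a function belongs to $\mathcal S_n$ if $\sup_\tau\|\partial_\tau^\gamma\partial_s^jg\|_{X_2}<\infty$ for all $\gamma$ and all $j\le n$. We set
$$|g|_{m,t}^2=\sum_{|\gamma|\le m}\int_{t_0}^t\|\partial_\tau^\gamma g\|^2,\qquad\nn{g}=\max_{|\gamma|\le1}\sup_\tau\|\partial_\tau^\gamma g\|_{X_2}+|g|_{5,T},$$
and use the analogous notation for functions of $\tau$ alone. Note that $\nn g\lesssim\nn{\partial_tg}$ and $|g|_{m,t}\lesssim|\partial_tg|_{m,t}$.

We apply the Moser estimates for products, commutators and compositions \cite[Section 13.3]{taylor} in the variable $\tau$, for fixed $(r,\theta)$. They show in particular that $\nn{fg}\lesssim\nn f\nn g$. In the same way, the interpolation inequality $\|g\|^2_{W^{n+1,\infty}}\lesssim\|g\|_{W^{1,\infty}}\|g\|_{H^{2n+3}}$ in $\tau$ yields
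\begin{equation}\label{interp}
\max_{|\gamma|\le n+1}\sup_\tau\|\partial_\tau^\gamma g\|_{X_1}^2\lesssim\nn g\ |g|_{2n+3,T}.
\end{equation}

\begin{theorem}\label{linear}
There is $\varepsilon_1>0$ with the following property. Let $M-M_0$, $b$, $F$, $F_0\in\mathcal S_0$, with $\nn{\partial_tM}+\nn{\partial_tb}\le\varepsilon_1$. Let $F$ and $F_0$ be supported in $|(r,z)|\le R_0$. Then \eqref{L} has a solution with $DZ\in\mathcal S_0$, and
\begin{gather}
\nn{DZ}\lesssim\nn{\partial_tF}+\nn{F_0},\label{main}\\
\frac d{dt}|DZ|_{m,t}^2\lesssim_m|DZ|_{m,t}^2+|\partial_tF|_{m,t}^2+|F_0|_{m,t}^2+\nn{DZ}^2\big(|\partial_tM|_{m,t}^2+|\partial_tb|_{m,t}^2\big).\label{tame}
\end{gather}
\end{theorem}
\begin{proof}
\emph{Existence.} We use Galerkin approximations in $\mathcal V$. Their mass matrices are positive definite by Theorem \ref{coercive}. The estimate of Lemma \ref{energy}a) holds for them and, by induction and Gronwall's lemma, bounds all their time derivatives. A weak limit solves \eqref{L} and is smooth in $t$ with values in $\mathcal V$. Applying Lemma \ref{energy}a) to difference quotients in $z$ and their time derivatives, we obtain $|DZ|_{m,T}<\infty$ for all $m$. By Lemma \ref{energy}b), $Z$ is supported in $|(r,z)|\le R$.

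\emph{Regularity.} By Sobolev's embedding, all $\partial_\tau^\gamma DZ$ are bounded in $X_0$, uniformly in $\tau$. For fixed $\tau$, $Z$ solves \eqref{ell} with the right hand side
\begin{equation}\label{frozen}
\int(F^\perp-M^{\perp\tau}\partial_\tau\ul Z)\cdot D_\perp\tY+\big(F_0+\dv_\tau(M\,DZ-F)^\tau\big)\cdot\ul\tY\,dr\,d\theta-bZ^0\tY^0 .
\end{equation}
The equation for $\partial_\tau^\gamma Z$ follows by differentiation. It contains the additional term $[\partial^\gamma_\tau,M^{\perp\perp}]D_\perp Z$, which has lower order in $\tau$. Suppose that all $\partial_\tau^\gamma DZ$ are bounded in $X_{j-1}$. Then \eqref{low}, Theorem \ref{elliptic} and induction on $|\gamma|$ show that they are bounded in $X_j$. Taking $j=1$ and then $j=2$ gives $DZ\in\mathcal S_0$.

\emph{Estimates.} Apply Lemma \ref{energy}a) to $\partial_\tau^\gamma Z$ for $|\gamma|\le m$. We have
$$\partial_t[\partial_\tau^\gamma,M]DZ=[\partial_\tau^\gamma,\partial_tM]DZ+[\partial_\tau^\gamma,M]\partial_tDZ .$$
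By the Moser estimates, its $L^2$ norm up to time $t$ is $\lesssim|DZ|_{m,t}+\nn{DZ}\,|\partial_tM|_{m,t}$. The commutator with $b$ is treated in the same way, using \eqref{low}. This proves \eqref{tame}. Let $d$ denote the right hand side of \eqref{main}. Gronwall's lemma gives
$$|DZ|_{5,T}\lesssim d+\varepsilon_1\nn{DZ}.$$
Next use Theorem \ref{elliptic} with $j=2$ for \eqref{frozen} and its first derivatives in $\tau$. Together with \eqref{low} and \eqref{interp} this gives
\begin{align*}
\max_{|\gamma|\le1}\sup_\tau\|\partial_\tau^\gamma DZ\|_{X_2}&\lesssim d+\varepsilon_1\nn{DZ}+\max_{|\gamma|\le2}\sup_\tau\|\partial_\tau^\gamma DZ\|_{X_1}\\
&\lesssim d+\varepsilon_1\nn{DZ}+\nn{DZ}^{1/2}|DZ|_{5,T}^{1/2}.
\end{align*}
As $\nn{DZ}$ is finite, \eqref{main} follows for small $\varepsilon_1$.
\end{proof}

\section{Existence and uniqueness}\label{nonlin}

\subsection{Nearly straight fronts}

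We now solve
\begin{equation}\label{N}
\mathcal N(Y;\tY)=\int F\cdot D\tY+F_0\cdot\ul\tY\,dm\,dt\qquad\text{for all test pairs supported in }t<T .
\end{equation}

\begin{theorem}\label{small}
a) Let $F,F_0$ be conormal, and let $h$ be smooth with bounded derivatives. Assume that they vanish for $t\le t_0$ and outside a fixed bounded set in $(r,z)$, respectively in $z$. Let their derivatives of order at most $8$ be bounded by a sufficiently small $\varepsilon$. Then \eqref{N} has a normalized conormal solution $Y$. It vanishes for $t\le t_0$ and for large $|(r,z)|$, and $\nn{\partial_tDY}\lesssim\varepsilon$.

b) Let two normalized conormal pairs with small $\sup|DY|$ solve \eqref{N} over a ball of radius $\rho$ in $(r,z)$. If they agree there for $t\le t_1$, they agree at time $t>t_1$ over the concentric ball of radius $\rho-c_1(t-t_1)$.
\end{theorem}
\begin{proof}
In b), the difference solves \eqref{L} without sources. The coefficients $M$ and $b$ are the averages of $\partial^2L$ and $\partial_ph$ over the segment between the two solutions. So Lemma \ref{energy}b) applies. We prove a) in four steps, with $R_0$ chosen to contain the supports of all sources.

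\emph{Step 1: Iteration.} As everything vanishes for $t\le t_0$, equation \eqref{N} is equivalent to its derivative in time. Let $Z_0=0$ and $Y_n=\int_{t_0}^tZ_n$. Let $Z_{n+1}$ solve \eqref{L} with
$$M_n=\partial^2L(\theta,DY_n),\qquad b_n=(\partial_ph)(\tau,Y_n^0),$$
with the sources $\partial_tF$, $\partial_tF_0$, and with the source $g_n=-(\partial_th)(\tau,Y_n^0)$ on the front. If $\nn{DZ_n}$ is small, then
$$\nn{\partial_tM_n}\lesssim\nn{DZ_n},\qquad\nn{\partial_tb_n}+\nn{\partial_tg_n}\lesssim\varepsilon .$$
By Theorem \ref{linear} and induction, all $Z_n$ exist and satisfy $\nn{DZ_n}\le C\varepsilon$.

For fixed $m$ let $e_n(t)=|DZ_n|^2_{m,t}$. By \eqref{tame} and the Moser estimates, $e_{n+1}'\le C_m(1+e_n+e_{n+1})$. Gronwall's lemma, applied to $\max_{j\le n}e_j$, bounds $e_n$ uniformly in $n$.

The difference $Z_{n+1}-Z_n$ solves \eqref{L} with the coefficients $M_n$, $b_n$. Its sources are $(M_{n-1}-M_n)DZ_n$ and, on the front, $(b_{n-1}-b_n)Z_n^0+g_n-g_{n-1}$. Their time derivatives are $O(\varepsilon\,|DZ_n-DZ_{n-1}|_{0,T})$ in $L^2$. By Lemma \ref{energy}a), $DZ_n$ converges in $L^2$, and hence in every norm $|\cdot|_{m,T}$. The limit $Y$ of $Y_n$ solves \eqref{N}. It satisfies $\nn{\partial_tDY}\lesssim\varepsilon$ and $|DY|_{m,T}<\infty$ for all $m$.

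\emph{Step 2: Derivatives in $\tau$.} By \eqref{interp}, all $\tau$-derivatives of $DY$ and of $A(\theta,DY)$ are bounded in $X_1$. By \eqref{low}, $\ul Y\in\mathcal S_0$ and $Y^0$ is smooth. We may therefore include the term with $h$ in the conormal sources $F,F_0$. For fixed $\tau$, equation \eqref{N} then reads
\begin{equation}\label{Nfrozen}
\int A^\perp(\theta,DY)\cdot D_\perp\tY=\int F^\perp\cdot D_\perp\tY+Q\cdot\ul\tY,\qquad Q=F_0+\dv_\tau(A(\theta,DY)-F)^\tau .
\end{equation}
For $|\gamma|\ge1$, $\partial_\tau^\gamma Y$ thus solves \eqref{ell} with $M=\partial^2L(\theta,DY)$. The coefficient of $\ul\tY$ on the right is $\partial_\tau^\gamma Q\in X_1$. The coefficient of $D_\perp\tY$ involves $\tau$-derivatives of $\ul Y$, and those of $D_\perp Y$ of order less than $|\gamma|$. Theorem \ref{elliptic} and induction give $DY\in\mathcal S_0$.

\emph{Step 3: Derivatives in $s$.} Suppose that $DY\in\mathcal S_n$. Since
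$$\partial_s\ul Y=r\,(r^{1/2}\partial_rw,\partial_r\psi)+(\tfrac12r^{1/2}w,0),$$
we have $\ul Y\in\mathcal S_{n+1}$. The radial primitive
$$Q^\sharp=\Big(r^{-1/2}\int_0^r\rho^{1/2}Q^w\,d\rho,\ \int_0^rQ^\psi\,d\rho\Big)$$
also has $n+1$ derivatives in $s$. For a cut-off function $\chi(r)$ equal to $1$ on the support of $Q$,
$$\int Q\cdot\ul\tY=-\int\chi\,Q^\sharp\cdot(r^{1/2}\partial_r\tilde w,\partial_r\tilde\psi)-\int\chi'\,Q^\sharp\cdot\ul\tY .$$
After enlarging $R$, we may therefore assume that $F^\perp$ and $Q$ in \eqref{Nfrozen} lie in $\mathcal S_{n+1}$.

Now use the dilations \eqref{dil} of $\mathcal V_\perp$. They translate $D_\perp Y$ in $s$. They preserve \eqref{Nfrozen} if $\partial_\tau\ul Y$, $F^\perp$ and $Q$ are translated as well and $Q$ is multiplied by $\delta$. Hence the difference quotients in $s$ of $\partial_\tau^\gamma\partial_s^nD_\perp Y$ come from pairs in $\mathcal V_\perp$ which solve equations of the form \eqref{ell}. The coefficient is $O(\varepsilon)$-close to $M_0^{\perp\perp}$ in $X_2$. By induction on $|\gamma|$, the right hand sides are bounded in $X_2$, uniformly in the step size. Theorem \ref{elliptic} gives $DY\in\mathcal S_{n+1}$.

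\emph{Step 4: Derivatives in $\theta$.} Let $P=r^{-1/2}\partial_\theta w$. Let $\Phi^\tau$, $\Phi^r$, $\Phi^\theta$ be the components of $A(\theta,DY)-F$ dual to $r^{1/2}\partial_\tau w$, $r^{1/2}\partial_rw$, $P$. Test pairs with $\tilde\psi=0$ show that
$$\partial_\theta\Phi^\theta+(\partial_s+\tfrac12)\Phi^r+r\dv_\tau\Phi^\tau+rF_0^w=\nu(\tau,r)\,\Theta(\theta)$$
in the sense of distributions. Integration against $\Theta$ shows that the multiplier $\nu$ is conormal.

Suppose that $DY$ and all its derivatives in $(\tau,s)$ have $l$ bounded derivatives in $\theta$. By the last equation, $\Phi^\theta$ has $l+1$. So do the components of $DY$ other than $P$, because
$$\partial_\theta(r^{1/2}\partial_rw)=(\partial_s+\tfrac12)P,\qquad\partial_\theta(r^{1/2}\partial_\tau w)=r\partial_\tau P,\qquad\partial_\theta\psi=0 .$$
At $DY=0$, the matrix $\partial\Phi^\theta/\partial P$ is bounded below by $\mu-v^2>0$. By the implicit function theorem, $P$ has $l+1$ derivatives as well. Hence $Y$ is conormal.
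\end{proof}

\subsection{Curved fronts}

Every regular solution is nearly steady at small scales. Consider a point of the front at $t=0$. After a rigid motion it is the origin, and $\ell_z(0)=0$. Put $v=\ell_t(0)$. By \eqref{Pc}, $k(0)\ne0$. Dividing $u$ by $k(0)$ and $\kappa$ by $k(0)^2$, we may assume $k(0)=1$ and $\kappa(0)=\kappa_0$. The rescaled functions
$$u_\delta=\delta^{-1/2}(u(\delta\,\cdot)-u(0)),\qquad\ell_\delta=\delta^{-1}\ell(\delta\,\cdot)$$
solve \eqref{P} with the toughness $\kappa_\delta=\kappa(\delta\,\cdot)$. Let $\mathcal C_\rho=\{|t|<\rho,\ |(r,z)|<\rho\}$.

\begin{lemma}\label{gauge}
For small $\delta$, the solution $(u_\delta,\ell_\delta)$ is given on $\mathcal C_3$ by a normalized conormal pair $Y$. As $\delta\to0$, $\ul Y$ and $DY$ tend to $0$ uniformly, with all derivatives in $(\tau,s,\theta)$. The pair $Y(t)$ depends only on the solution at time $t$. For a solution given for $t\le0$, the same holds on $\mathcal C_3\cap\{t\le0\}$.
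\end{lemma}
\begin{proof}
On bounded sets, $\ell_\delta-vt\to0$ in $C^\infty$. By Definition \ref{regdef} and Theorem \ref{expansion}, $\bar u_\delta-S$ and $r^{1/2}\nabla_{x,y}(\bar u_\delta-S)$ tend to $0$ with all derivatives in $(\tau,s,\theta)$. We look for $\psi=\ell_\delta-vt+rq$ with $q=q(\tau,s)$, so that $w=\bar u_\delta(t,x+rq,y,z)-S$. As $\int\Theta=0$, the condition $\Pi w=0$ becomes
$$\int_0^\pi\Big(r^{-1/2}\big(\bar u_\delta(t,r\cos\theta+rq,r\sin\theta,z)-\bar u_\delta(t,0,0,z)\big)-S(\cos\theta,\sin\theta)\Big)\cdot\Theta\,d\theta=0 .$$
For $|q|\le\frac12$ the left hand side converges, uniformly with all derivatives in $(\tau,s,q)$, to
$$\int_0^\pi\big(S(\cos\theta+q,\sin\theta)-S(\cos\theta,\sin\theta)\big)\cdot\Theta\,d\theta=q+O(q^2).$$
The implicit function theorem gives a unique small solution $q$, and it tends to $0$ with all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem A]
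\emph{Existence near the front.} Let $Y^-$ be the pair from Lemma \ref{gauge}, defined for $t\le0$. Extend it to $t>0$ by Seeley's extension operator in $t$. This operator is linear, so the extension is admissible and normalized. Multiply it by a cut-off function of $(t,r,z)$ which is supported in $\mathcal C_2$ and equals $1$ on $\mathcal C_1$. Call the result $Y^a$. Let $h$ be $\frac12(\kappa_\delta(vt+p,z)-\kappa_0)$ times a cut-off function which is supported in $|t|,|z|,|p|\le2$ and equals $1$ for $|t|,|z|,|p|\le1$.

Choose $\chi(t,r,z)$ supported in $\mathcal C_1$ and equal to $1$ on $\mathcal C_{1/2}$. Consider, for $t<1$, the equation
\begin{equation}\label{aux}
\mathcal N(Y;\tY)=\mathcal N(Y^a;(1-\chi)\tY).
\end{equation}
Its right hand side has the form \eqref{N} with conormal $F,F_0$. These sources and $h$ tend to $0$ with all derivatives as $\delta\to0$. For small $\delta$, Theorem \ref{small}a) with $t_0=-2$ provides a solution $Y$.

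By Theorem \ref{equiv}, $\mathcal N(Y^a;\chi\tY)=0$ if $\tY$ is supported in $t<0$. So $Y^a$ also solves \eqref{aux} for $t<0$, and $Y=Y^a$ there by Theorem \ref{small}b). The right hand side of \eqref{aux} vanishes for test pairs supported in $\mathcal C_{1/2}$. By Theorem \ref{equiv}, $Y$ therefore defines a regular solution of \eqref{P} near the origin. It extends $(u_\delta,\ell_\delta)$, and we undo the scaling.

\emph{Uniqueness near the front.} Two extensions have the same tangent, speed and coefficient $k$ at the origin. For small $\delta$, Lemma \ref{gauge} represents them by small normalized pairs which agree for $t\le0$. By Theorem \ref{equiv} and Theorem \ref{small}b), they agree near the origin.

\emph{Conclusion.} Near a point of $\{t=0\}$ which is not on the front, the problem is linear. The boundary condition is either the traction free one or $u_2=\sigma_{12}=\sigma_{32}=0$. We cut off the Cauchy data and solve the corresponding half-space problem in the energy class. By finite speed of propagation this gives a local extension, which is unique near the point.

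So every point of $\{t=0\}$ has a neighborhood with an extension, and any two extensions agree near their common points in $\{t=0\}$. Choose a locally finite cover by such neighborhoods and shrink it. The extensions then agree on the overlaps within a smaller neighborhood of $\{t=0\}$, and so define one solution. This proves a).

Let the crack be bounded. Outside a large ball, the symmetric continuation of $u$ solves the Lam\'e system in $\R^3$. There the extension exists and is unique for a uniform time. The remaining part of $\{t=0\}$ is compact, which gives $T>0$. For the same reason, two solutions which agree up to some time agree slightly beyond it. By continuity they agree on their common interval of existence. This proves b).
\end{proof}

\section{Application to variable toughness: Crack front waves}\label{appl}

The calculations in \cite{mr, rf, wm} describe the first order response of a steady front to a perturbation. We now show that the linearized problem approximates an exact solution of \eqref{P}.

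\begin{proof}[Proof of Theorem B]
Let $h=\frac12\varepsilon\kappa_0\,g(vt+p,z)\,\chi(t)$, where $\chi=0$ for $t\le-2$ and $\chi=1$ for $t\ge-1$. For small $|\varepsilon|$, Theorem \ref{small}a) with $F=F_0=0$ gives a pair $Y$ with bounded support and $\nn{\partial_tDY}\lesssim|\varepsilon|$. Since $h(t,z,0)=0$ for $t\le0$, part b) shows that $Y=0$ for $t\le0$. By Theorem \ref{equiv}, $Y$ defines a regular solution of \eqref{P}, with $\ell=vt+Y^0$ and $V=v+O(\varepsilon)$. Any two solutions as in the theorem agree outside a bounded set. Uniqueness therefore follows from Theorem A\,a) by compactness and continuity, as above.

The linearized problem is \eqref{L} with $M=M_0$, $b=0$ and the source $-\frac12\kappa_0\,g(vt,z)$ on the front. Let $Y_1$ be its solution from Theorem \ref{linear}, and $\ell_1=Y_1^0$. Then $Y-\varepsilon Y_1$ solves the same linear equation with the source $M_0DY-A(\theta,DY)$, and with $h(\tau,0)-h(\tau,Y^0)$ on the front. The time derivatives of both are $O(\varepsilon^2)$ in the norm $\nn\cdot$. By Lemma \ref{energy}a) the solution of this equation is unique. So \eqref{main}, with a larger $R_0$, gives $\nn{D(Y-\varepsilon Y_1)}\lesssim\varepsilon^2$. By \eqref{low}, $\sup|\ell-vt-\varepsilon\ell_1|\lesssim\varepsilon^2$.
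\end{proof}

\end{document}
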